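\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\setlist[enumerate,1]{label=\upshape(\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\IP}{\mathbb P}
\newcommand{\IC}{\mathbb C}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IF}{\mathbb F}
\newcommand{\IH}{\mathbb H}
\newcommand{\IT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Lagrangian Fibrations of O'Grady's Sixfolds and their General Singular Fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

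\begin{abstract}
We classify the Lagrangian fibrations on hyperk\"ahler manifolds of type OG6 up to bimeromorphic maps and twists. They correspond to the points $y\in\IP^4$, taken modulo $\fS_6$, that are not singular points of the Igusa quartic. Their fibres are abelian threefolds attached to the lines through $y$. This supplies the missing counterpart, for O'Grady's sixfolds, of the Beauville--Mukai and Laza--Sacc\`a--Voisin systems.

We deduce an equation for the discriminant of every such fibration, and show that the general singular fibres which occur are exactly those of types $\mathrm I_1$, $\mathrm I_2$ and $\mathrm I_4$.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns Lagrangian fibrations $f\colon X\to\IP^n$ of compact hyperk\"ahler manifolds and their fibres over general points of the discriminant. For $n=1$ these fibres were classified by Kodaira. Matsushita \cite{Mat01}, Hwang and Oguiso \cite{HO}, and Kim \cite{Kim1} extended his list to higher dimensions by local methods, but it is not known which entries occur on compact manifolds. Multiple fibres have recently been excluded \cite{Kim2,KOS,KV}. Sawon \cite{Saw2} conjectures that only semistable fibres occur when $f$ is very general, and in that case Kim, Oguiso and Shinder \cite{KOS} reduce the possibilities to the types I, II, III and IV.

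Special fibrations are usually studied through a geometric model. Czapli\'nski, Krug, Lehn and Rollenske \cite{CKLR} do this for Beauville--Mukai systems, where they find general singular fibres with intersection graphs of types $\tilde A$, $\tilde D$ and $\tilde E$. Three of the four known types of hyperk\"ahler manifolds have models with the full number $b_2-4$ of parameters, twists being disregarded. These are built from curves on K3 surfaces \cite{Mar2}, curves on abelian surfaces \cite{Deb,Wie}, and hyperplane sections of cubic fourfolds \cite{LSV,DMS}. For O'Grady's sixfolds \cite{OG} four parameters are needed, while the known models \cite{Rap,MRS} depend on a principally polarised abelian surface and so have three. We construct the whole family and determine the general singular fibres of all its members.

Let $x_\sigma$, $\sigma\in\IF_2^2$, be coordinates on $\IP^3$. The quartic
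\begin{equation}\label{eq:Q}
 \sum_\sigma x_\sigma x_{\sigma+\alpha}x_{\sigma+\beta}x_{\sigma+\alpha+\beta}
\end{equation}
depends only on the subgroup generated by $\alpha,\beta\in\IF_2^2$. Ordering the five subgroups by size, we get a morphism $Q\colon\IP^3\to\IP^4$. Its image is the \emph{Igusa quartic} $I=\{F=0\}$, where
\[
 F=u_4^4+(u_0^2-u_1^2-u_2^2-u_3^2)u_4^2+u_1^2u_2^2+u_1^2u_3^2+u_2^2u_3^2-2u_0u_1u_2u_3 .
\]
It is singular along $15$ lines and its group of linear automorphisms is $\fS_6$. Ten hyperplanes, the \emph{tropes}, meet it in twice a smooth quadric.

A smooth point $r\in I$ is the modulus of a principally polarised abelian surface $(J_r,\Theta)$ with a level two structure, and this structure identifies $|2\Theta|/J_r[2]$ with $I$. A second point $p\in I$ therefore gives a curve $C(p,r)\in|2\Theta|$, up to translation. If this curve is smooth, then
\[
 P(p,r):=\ker\bigl(\Jac C(p,r)\to J_r\bigr)
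\]
is an abelian threefold with a polarisation of type $(1,2,2)$.

For $z\in\IP^3$, a line through $Q(z)$ that is not contained in $I$ meets $I$ in three further points, counted with multiplicity. We call them the \emph{residual points}. By a \emph{twist} of a Lagrangian fibration we mean a degenerate twistor deformation; it has the same base and the same fibres. Two fibrations are \emph{equivalent} if one is bimeromorphic, as a fibration, to a twist of the other.

\begin{theorem}\label{thm:A}
\leavevmode
\begin{enumerate}
\item For every $y\in\IP^4\setminus\Sing I$ there is a smooth projective variety $X_y$ of type OG6 with a Lagrangian fibration $f_y\colon X_y\to\IP^3$ and a rational section, such that
\[
 f_y^{-1}(z)\cong P(Q(z),r)\qquad\text{for general }z\in\IP^3 .
\]
Here $r$ is any residual point on the line through $y$ and $Q(z)$.
\item Every Lagrangian fibration of a manifold of type OG6 is equivalent to some $f_y$. The fibrations $f_y$ and $f_{y'}$ are equivalent if and only if $y'\in\fS_6\cdot y$.
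\end{enumerate}
\end{theorem}

It is part of the statement that the three residual points give the same threefold. For $y\in I$ one may take $r=y$ and recovers the fibration over $|2\Theta|$. For very general $y$ the transcendental lattice of $X_y$ has rank six, so $X_y$ is not birational to any of the examples obtained from sheaves on abelian surfaces.

Our second result describes the singular fibres. Write
\[
 F(Q(z)+ty)=t\,(F_1+F_2t+F_3t^2+F_4t^3),
\]
and let $\delta_y(z)$ be the discriminant of the cubic in brackets. As $F_k$ has degree $16-4k$ in $z$, it defines a divisor $\Delta_y\subset\IP^3$ of degree $24$. A fibre has type $\mathrm I_k$ if it consists of $k$ $\IP^1$-bundles over an abelian surface, glued in a cycle along sections.

\begin{theorem}\label{thm:B}
Let $f$ be equivalent to $f_y$. Its discriminant is the support of $\Delta_y$, and the general fibre over a component of multiplicity $k$ has type $\mathrm I_k$. The multiple components of $\Delta_y$ are as follows.
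\begin{enumerate}
\item If $y\notin I$, there is one double quadric for each trope through $y$.
\item If $y\in I$ lies on no trope, there is one double Kummer quartic.
\item If $y\in I$ lies on a trope, there is one quadric of multiplicity four.
\end{enumerate}
\end{theorem}

Thus in type OG6 the conclusion of Sawon's conjecture holds for every fibration, and none of the non-reduced fibres of \cite{CKLR} occurs. Our method does not address the conjecture for unknown deformation types.

The proofs rest on a count of degrees. Theta constants attach to a general $(1,2,2)$-polarised threefold a line in $\IP^4$ and a point of $I$ on it, and these determine the threefold. They are given by modular forms of weights $4$ and $10$, which vanish at the relevant boundary to orders at least $\frac12$ and $\frac32$. On a line in the base of an OG6 fibration the Hodge bundle has degree $4$, and there are $24$ degenerations. The two resulting maps on $\IP^3$ therefore have degrees at most $16-12$ and $40-36$. This forces the point to be $Q(z)$ and the lines to be concurrent.

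Section~\ref{sect:igusa} collects what we need about the Igusa quartic, and Section~\ref{sect:theta} introduces the modular forms. In Section~\ref{sect:class} we attach a point $y$ to every fibration and compute the singular fibres. Section~\ref{sect:moduli} shows that every $y$ occurs, and finishes the proofs. In Section~\ref{sect:remarks} we answer a question from \cite{CKLR} on K3 surfaces and discuss related work. We work over $\IC$.

\section{Generalities concerning the Igusa quartic}\label{sect:igusa}

\subsection{Abelian surfaces with level structure}

Let $G\cong(\IZ/2)^4$ be the subgroup of $\mathrm{PGL}_4$ generated by the substitutions $x_\sigma\mapsto x_{\sigma+\alpha}$ and $x_\sigma\mapsto(-1)^{\beta\cdot\sigma}x_\sigma$. The same substitutions generate the Heisenberg group in $\mathrm{GL}_4$, whose commutator is a symplectic pairing on $G$. Let $I^\circ\subset I$ be the complement of the tropes. It lies in the smooth locus $I_{\rm reg}$. The following facts are classical; see \cite{vdG}, \cite[\S10.3]{Dol} and \cite{Ver}.

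\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} The map $Q\colon\IP^3\to I$ is the quotient by $G$, and is \'etale over $I_{\rm reg}$. The preimage of a trope is a double quadric. All singular points of $I$ have multiplicity two. The normaliser of $G$ induces the action of $\mathrm{Sp}_4(\IF_2)\cong\fS_6$ on $I$.
\item\label{I2} A symplectic isomorphism $J[2]\cong G$ determines, up to $G$, equivariant identifications of $|2\Theta|$ and $|2\Theta|^\vee$ with $\IP^3$. Sending $J$ to the image of its origin under $J\to|2\Theta|^\vee\to I$ identifies the moduli space of surfaces with level structure with $I_{\rm reg}$, equivariantly for $\fS_6$. The Jacobians form $I^\circ$.
\item\label{I3} For $r\in I^\circ$ the tangent hyperplane $\IT_rI$ cuts out a Kummer quartic, whose nodes are $r$ and $15$ points of $\Sing I$. For general $r$ this surface contains no line. For $r\in I_{\rm reg}\setminus I^\circ$ the tangent hyperplane is the unique trope through $r$.
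\item\label{I4} For $r\in I^\circ$ the singular members of $|2\Theta|$ form $16$ planes and a Kummer quartic. The general point of each plane is an irreducible curve with one node. The quartic parametrises the curves $\Theta_x+\Theta_{-x}$. The singular members outside the quartic are nodal and have no separating node.
\end{enumerate}

If $C=C(p,r)$ is smooth, the lattice $\Lambda$ of $P(p,r)$ is the kernel of the surjection $H_1(C,\IZ)\to H_1(J_r,\IZ)$. Its orthogonal complement has type $(2,2)$. Hence $\Lambda$ has type $(1,2,2)$, and there is a natural symplectic isomorphism $\Lambda^\vee/\Lambda\cong J_r[2]\cong G$.

\subsection{Lines through a point}

Fix $y\in\IP^4\setminus\Sing I$. A general line through $y$ is transversal to $I$, so $\delta_y\neq0$. If $y\in I$, then $F_4=0$ and
\begin{equation}\label{eq:delta}
 \delta_y=F_3^2\,(F_2^2-4F_1F_3),
\end{equation}
where $F_3$ is the pull-back under $Q$ of the equation of $\IT_yI$. We call a line \emph{ordinary} if it misses $\Sing I$ and all its local intersection numbers with $I$ are at most two.

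\begin{lemma}\label{lem:lines}
\leavevmode
\begin{enumerate}
\item If $z$ is a general point of a surface $D\subset\IP^3$, the line through $y$ and $Q(z)$ is ordinary.
\item The multiple components of $\Delta_y$ are those listed in Theorem~\ref{thm:B}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be the projection from $y$. A cone in $I$ with vertex $y$ would lie in $\IT_yI$, so by \ref{I3} the surface $Q(D)$ is not such a cone. Hence $\pi(Q(D))$ is a surface. For (i) it remains to see that the non-ordinary lines through $y$ form a family of dimension at most one.

This is clear for the lines meeting $\Sing I$. It also holds for the lines with contact at least three at $y$, because $\IT_yI\cap I$ has multiplicity two there. Suppose that a two-dimensional family of lines has contact at least three at smooth points $x\neq y$. These points fill a surface $\Sigma$ on which $\pi$ is generically finite. So at a general $x\in\Sigma$, the hyperplane $\IT_xI$ is spanned by $y$ and the tangent plane of $\Sigma$.

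Differentiating $\partial_yF=0$ along $\Sigma$ shows that $y$ is orthogonal to this plane for the Hessian of $F$ at $x$. The equation $\partial_y^2F(x)=0$ says that $y$ is orthogonal to itself. Hence $x$ is not a node of $\IT_xI\cap I$, and by \ref{I3} the surface $\Sigma$ is the quadric of a trope. But then our lines lie in the trope and are transversal to $\Sigma$ in it, so their contact with $I$ is two. This contradiction proves (i).

Now let $D$ be a component of $\Delta_y$, and let $r$ be the double residual point for a general $z\in D$. By (i), it differs from $Q(z)$ and from the third residual point. If $r=y$, then $F_3(z)=0\neq F_2(z)$. By \eqref{eq:delta} and \ref{I3} we obtain the components in Theorem~\ref{thm:B}(ii) and (iii); that the quartic $\{F_3=0\}$ is itself a Kummer surface is part of Lemma~\ref{lem:smooth} below.

Suppose $r\neq y$. Near $r$ the map $\pi|_I$ is a double cover branched along a smooth surface $B$. Up to a unit, $\delta_y$ is the pull-back of the equation of $B$ under $\pi\circ Q$. So the multiplicity of $D$ is the contact of the line with $I$ at $Q(z)$, which is one or two. If it is two, then $\IT_rI$ and $\IT_{Q(z)}I$ both equal the cone over the tangent plane of $B$. By \ref{I3} this hyperplane is a trope through $y$, and $Q(D)$ is its quadric. The line meets this quadric only in $r$ and $Q(z)$, so $y\notin I$. Conversely, if $y\notin I$ lies on a trope, the general line through $y$ in the trope is bitangent to $I$, and we get a double quadric.
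\end{proof}

\section{Abelian threefolds of type $(1,2,2)$}\label{sect:theta}

\subsection{Three collinear points}

For $\Omega$ in the Siegel space $\IH_3$ put $A_\Omega=\IC^3/(\Omega\IZ^3+\mathrm{diag}(1,2,2)\IZ^3)$. Let $\Lambda$ be its symplectic lattice and $\Gamma=\mathrm{Sp}(\Lambda)$. A \emph{level structure} is a symplectic isomorphism of the kernel $\Lambda^\vee/\Lambda$ of the polarisation with $G$. We give $A_\Omega$ its standard one. Let $\Gamma_0\subset\Gamma$ be the subgroup preserving it, and $\cA=\IH_3/\Gamma_0$.

For $a,b\in\{0,1\}$ define $\vartheta_{ab}(\Omega)\in\IC^4$ by
\[
 \vartheta_{ab}(\Omega)_\sigma=\sum_{n\in\IZ^3+\frac12(a,\sigma)}\exp(\pi i\,n\Omega n^t+\pi i\,bn_1).
\]
These are the values at the origin of the standard bases of sections of four symmetric line bundles $L_{ab}$ in the class of the polarisation. They are the only such bundles on whose sections $-1$ acts by a scalar. The sections of $L_{11}$ are odd, so that $\vartheta_{11}=0$, and those of the other three are even. We set
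\[
 R_1=Q(\vartheta_{10}),\qquad R_2=Q(\vartheta_{01}),\qquad R_3=-Q(\vartheta_{00})\qquad\text{in }\IC^5,
\]
and write $r_i=[R_i]\in I$ when $R_i\neq0$. The next lemma is a form of Riemann's theta relation, and we adapt its classical proof.

\begin{lemma}\label{lem:jacobi}
We have $R_1+R_2+R_3=0$.
\end{lemma}

\begin{proof}
Let $u=(\frac12,\frac12,\frac12,\frac12)$ and $e=(1,0,0,0)$. Let $D_4\subset\IZ^4$ be the lattice of vectors with even coordinate sum, so that $D_4^\vee=\IZ^4+\IZ u$. The value of \eqref{eq:Q} at $\vartheta_{ab}$ is the sum of
\[
 \exp\Bigl(\pi i\operatorname{tr}(N\Omega N^t)+\pi i\,b\sum\nolimits_k n_k\Bigr)
\]
over the $4\times3$ matrices $N=(n,m_1,m_2)$ with columns
\[
 n\in\IZ^4+au,\qquad m_j\in D_4^\vee+\tfrac12(0,\alpha_j,\beta_j,\alpha_j+\beta_j).
\]
Let $S_c$ be the corresponding sum with $b=0$ and $n\in D_4+c$. The values for $ab=00,01,10,11$ are
\[
 S_0+S_e,\qquad S_0-S_e,\qquad S_u+S_{u+e},\qquad S_u-S_{u+e}=0 .
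\]
Apply the orthogonal reflection $x\mapsto x-(\sum x_k)u$ to the columns of $N$. It preserves $N^tN$ and the ranges of the $m_j$, and exchanges $D_4+e$ with $D_4+u+e$. Hence $S_e=S_{u+e}=S_u$, which is the assertion.
\end{proof}

Since $F$ vanishes at $R_1$, $R_2$ and $R_1+R_2$, there are holomorphic functions $\varphi,\psi$ on $\IH_3$ with
\[
 F(aR_1+bR_2)=ab(a-b)(\varphi a+\psi b).
\]
We define
\[
 W:=R_1\wedge R_2,\qquad Z:=\psi R_1-\varphi R_2 .
\]
Where $Z\neq0$ we also have $W\ne0$. Then $[W]$ is a line, and it meets $I$ in $r_1+r_2+r_3+[Z]$. Substitution shows that a permutation of the $R_i$ fixes $Z$ and changes $W$ at most by a sign.

\subsection{Behaviour at the boundary}

For $v\in\Lambda$ with $\langle v,\Lambda\rangle=\IZ$, let $T_v$ be the Picard--Lefschetz transvection in $v$. We call it a \emph{simple transvection}. It lies in $\Gamma_0$. As $v$ belongs to a unimodular plane in $\Lambda$, it is conjugate in $\Gamma$ to $\tau\mapsto\tau+1$, where
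\[
 \Omega=\begin{pmatrix}\tau&w\\ w^t&\Omega'\end{pmatrix},\qquad q=e^{2\pi i\tau}.
\]
Let $\kappa(w)_\sigma=\sum_{m\in\IZ^2+\sigma/2}\exp(\pi i\,m\Omega'm^t+2\pi i\,mw^t)$. This is the Kummer map of the abelian surface with period matrix $(\Omega',2)$. The $R_i$ are holomorphic in $(q^{1/2},w,\Omega')$ near $q=0$, and the defining series give
\begin{equation}\label{eq:expansion}
 R_1=16\,q^{1/2}\,Q(\kappa(w/2))+O(q^{3/2}),\qquad R_2=Q(\kappa(0))+O(q^{1/2}).
\end{equation}

\begin{lemma}\label{lem:forms}
\leavevmode
\begin{enumerate}
\item We have $W=O(q^{1/2})$ and $Z=O(q^{3/2})$.
\item The map $\Omega\mapsto[W]$ to the Grassmannian of lines in $\IP^4$ is generically of rank six.
\item Under $\Gamma$, the vectors $W$ and $Z$ transform as modular forms of weights $4$ and $10$, up to constant invertible matrices. They define rational maps $[W]$ and $[Z]$ on $\cA$, equivariant for the change of level structure by $\fS_6$.
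\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients of $a^3b$ and $a^2b^2$ in $F(aR_1+bR_2)$ are $\varphi$ and $\psi-\varphi$. By \eqref{eq:expansion} we get $\varphi=O(q^{3/2})$ and $\psi=O(q)$, and (i) follows.

The map $Q\circ\kappa$ is finite on the abelian surface. So the leading terms in \eqref{eq:expansion} are independent for general $w$, and $r_1,r_2,r_3$ are distinct for general $\Omega$. The map $(r_1,r_2,r_3)$ extends to $q=0$. Its restriction there has generic rank five and satisfies $r_2=r_3$. Since $r_2\neq r_3$ in general, the generic rank of the whole map is six. By \ref{I3}, no line in $I$ passes through a general point of $I$. Hence $[W]$ determines the triple up to finitely many choices, which gives (ii).

An element $\gamma\in\Gamma$ permutes $L_{10},L_{01},L_{00}$, say by $\varepsilon$. Let $j(\gamma,\Omega)$ be the automorphy factor of weight one. The theta transformation formula \cite[Ch.~II, \S5]{Igu} says that each of the three vectors $\vartheta_{ab}(\gamma\Omega)$ is obtained from the corresponding vector at $\Omega$ by multiplication with $j(\gamma,\Omega)^{1/2}$ and a constant matrix. This matrix normalises $G$ and induces on it the action of $\gamma$. Thus
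\[
 R_{\varepsilon(i)}(\gamma\Omega)=c_i\,j(\gamma,\Omega)^2\,gR_i(\Omega),
\]
where $g\in\mathrm{GL}_5$ represents the image of $\gamma$ in $\fS_6$. Lemma~\ref{lem:jacobi} is the only linear relation between the $R_i$, so the constants $c_i$ are equal. This gives (iii).
\end{proof}

The $R_i$, being polynomials in theta constants, are scalar modular forms componentwise for a subgroup of finite index in $\Gamma$. We also note that the subgroup $\mathrm{SL}_2(\IZ)\subset\Gamma_0$ acting on the first symplectic plane permutes $r_1,r_2,r_3$ transitively.

\subsection{The Schottky--Jung relation}

\begin{lemma}\label{lem:SJ}
If $C(p,r)$ is smooth, then $P(p,r)$ has a period matrix $\Omega$ with $R_2(\Omega)\neq0$ and $r_2(\Omega)\in\fS_6\cdot r$. A general $\Omega\in\IH_3$ arises in this way.
\end{lemma}

\begin{proof}
The sections of $2\Theta$ are even, so $C=C(p,r)$ is symmetric and, being smooth, misses $J_r[2]$. Thus $C\to\bar C=C/\pm1$ is an \'etale double cover of a curve of genus three, given by some $\eta\in\Jac(\bar C)[2]$. Its Prym variety is $J_r$, and $P(p,r)=\Jac(\bar C)/\eta$. Conversely, a general \'etale double cover in genus three embeds in its Prym variety as a member of $|2\Theta|$; see \cite{Ver}.

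Choose a period matrix $\Pi$ of $\bar C$ for which $\eta=(\frac12,0,0)$. Then $P(p,r)=A_\Omega$ with $\Omega=2\Pi$. For the ten even characteristics $(\alpha,\beta)$ of genus two, the addition formula gives
\[
 \sum_\sigma(-1)^{\beta\cdot\sigma}\vartheta_{01}(\Omega)_\sigma\,\vartheta_{01}(\Omega)_{\sigma+\alpha}
 =\theta\begin{bmatrix}0&\alpha\\0&\beta\end{bmatrix}(\Pi)\;\theta\begin{bmatrix}0&\alpha\\1&\beta\end{bmatrix}(\Pi).
\]
At most one even theta constant of $\bar C$ vanishes, so $\vartheta_{01}(\Omega)\neq0$. By the Schottky--Jung relation \cite{FR}, the right-hand sides are proportional to the squares of the even theta constants of $J_r$. These squares are the values of the same ten quadrics at the image of the origin of $J_r$ in $\IP^3$, for a suitable level structure. The ten quadrics span all quadrics, so the two points of $\IP^3$ agree.
\end{proof}

\section{Classification of Lagrangian fibrations of type OG6}\label{sect:class}

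\subsection{Set-up and notation}

From now on $f\colon X\to\IP^3$ is a Lagrangian fibration of a compact hyperk\"ahler manifold of type OG6, not necessarily projective, and $L=f^*\cO(1)$. The base of a Lagrangian fibration of this type is always $\IP^3$ \cite[\S7]{MR}. We use the following results.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} There is a class $h\in H^2(X,\IZ)$ with Beauville--Bogomolov product $(h,L)=1$. It restricts to a polarisation of type $(1,2,2)$ on the smooth fibres, and $L^\perp/L\cong U^2\oplus\langle-2\rangle^2$ \cite{Rap}, \cite[\S7]{MR}.
\item\label{L2} The fibration extends over the Kuranishi space $S$ of $(X,L)$, which we take to be a small ball \cite{Mat16}. Any two fibrations of type OG6 are joined by a chain of such families; see \cite[\S7]{MR} and \cite{SV2}. The automorphisms acting trivially on $H^2$ form a local system of finite groups on $S$ \cite[Thm.~2.1]{HT}.
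\item\label{L3} Let $\omega$ be the symplectic form. For every $t\in\IC$ there is a twist of $f$ with period $[\omega]+tL$, and it is K\"ahler \cite{Vb,SV1}. For one value of $t$ the class $h$ has type $(1,1)$, and this twist is projective.
\item\label{L4} The discriminant of $f$ is a hypersurface, and the local monodromy about a prime divisor $D$ fixes a sublattice of rank at least four \cite{HO}. The general fibre over $D$ is not multiple \cite{Kim2,KOS}. If the local monodromy is the $k$-th power of a simple transvection, $k\ge0$, this fibre has type $\mathrm I_k$, and so is smooth for $k=0$. Indeed, pass to a projective twist and restrict to a general line. The N\'eron model is then semi-abelian, with $k$ components if $k>0$, and \cite[Thm.~1.1 and \S2]{Kim1} applies.
\item\label{L5} For very general $r\in I$, O'Grady's resolution of the Albanese fibre of the moduli space of sheaves with Mukai vector $(0,2\Theta,-2)$ on $J_r$ has a Lagrangian fibration $f^r$ over $|2\Theta|=\IP^3$. Its fibre over a smooth curve $z$ is a torsor under $P(Q(z),r)$ \cite{Rap}. Translations by $J_r[2]$ act trivially on $H^2$ \cite{MW} and induce $G$ on the base.
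\end{enumerate}

\subsection{The degree count}

Consider the following condition on $f$.
\begin{itemize}
\item[$(*)$] For all lines $\lambda\subset\IP^3$ in a non-empty open set, the local monodromies of $f$ along $\lambda$ are powers $T_{v_j}^{k_j}$ of simple transvections, with $k_j\geq0$ and $\sum k_j=24$.
\end{itemize}
By Zariski's theorem, these elements generate the monodromy group when $\lambda$ is general. So under $(*)$ we can choose a level structure on the family of smooth fibres. Then $[W]$ and $[Z]$ become rational maps on $\IP^3$, provided $Z$ does not vanish identically.

\begin{prop}\label{prop:degree}
Assume that $f$ satisfies $(*)$ and that $[Z]\colon\IP^3\dashrightarrow I$ is dominant and $G$-invariant. Then $[Z]=g\circ Q$ for some $g\in\fS_6$, and the lines $[W]$ pass through a common point of $\IP^4$.
\end{prop}

\begin{proof}
Let $\lambda$ be general. Then $X_\lambda=f^{-1}(\lambda)$ is smooth and $\omega_{X_\lambda/\lambda}=f^*\cO_\lambda(4)$ by adjunction. As the local monodromies are unipotent, $f_*\omega_{X_\lambda/\lambda}=\cO_\lambda(4)$ is the canonical extension of the Hodge line bundle \cite{Kaw}.

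Take a finite cover $\tilde\lambda\to\lambda$, of degree $N$ say, on which the components of the $R_i$ become sections of the square of this bundle. Then $W$ and $Z$ are vectors of sections of line bundles of degrees $16N$ and $40N$.

Near the $j$-th singular point, with $k_j>0$, choose a frame in which the monodromy is $\tau\mapsto\tau+k_j$. Then $w$ and $\Omega'$ extend holomorphically, $q$ vanishes to order $k_j$, and the standard volume form of $\IC^3$ generates the canonical extension. By Lemma~\ref{lem:forms}(i) and (iii), the components of $W$ have at least $\frac12\cdot24N$ common zeros on $\tilde\lambda$, and those of $Z$ at least $\frac32\cdot24N$. Hence both $[W]$ and $[Z]$ are given on $\IP^3$ by forms of degree at most four.

Write $[Z]$ with five forms without common factor. They are linearly independent, because $[Z]$ is dominant, and the Heisenberg group acts on them by a single character. Their degree is even, since $-1$ is a commutator. Each character occurs at most once among the quadrics, and each non-trivial character occurs twice among the quartics. So the five forms are a basis of the invariant quartics, and $[Z]=g\circ Q$ for a linear automorphism $g$ of $I$.

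Now represent $[W]$ by a non-zero form $W'$ of degree $d\leq4$ with values in $\bigwedge^2\IC^5$. We have $gQ\wedge W'=0$. The components of $gQ$ have no common zero, so they generate an ideal of depth four, and their Koszul complex is exact at $\bigwedge^2\IC^5$. Hence $W'=gQ\wedge y$, where $y$ is a vector of forms of degree $d-4$. Therefore $d=4$ and $y$ is constant.
\end{proof}

\subsection{The fibration over $|2\Theta|$}

\begin{lemma}\label{lem:star}
The fibration $f^r$ and its small deformations satisfy $(*)$.
\end{lemma}

\begin{proof}
By \ref{I4}, a general pencil $\lambda_0\subset|2\Theta|$ has $16$ irreducible members with one node and four members $\Theta_x+\Theta_{-x}$. The two vanishing cycles of a reducible member are homologous up to sign. So the local monodromies are $T_v$ sixteen times and $T_v^2$ four times, for primitive classes $v\in\Lambda$.

Suppose that $\langle v,\Lambda\rangle\neq\IZ$, so that $\langle v,\Lambda\rangle=2\IZ$. Then intersection with $v$ modulo two is the restriction of a non-zero class in $H^1(J_r,\IF_2)$. The associated double cover of $J_r$ splits over the smooth locus of the singular member. This is impossible for $\Theta_x+\Theta_{-x}$, because $H_1(\Theta)\to H_1(J_r)$ is onto. For a curve with one node, the preimage would consist of two translates $C'$, $C''$ of one curve, meeting transversally in at most two points. But $C'\cdot C''=\frac14(C'+C'')^2=4$. Hence all $T_v$ are simple.

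Let $B$ be a small ball in $\IP^3$ about one of the $20$ points, with local monodromy $T_v^k$. By the local invariant cycle theorem for $X_{\lambda_0}$, the invariant rational classes in $H^1$ of a nearby fibre come from the singular fibre. After shrinking $S$ and $B$, they extend to the whole family over $S\times B$. So the monodromy of this family fixes $v^\perp$, and consists of powers of $T_v$.

Consequently $q$ is single-valued and bounded where the fibres are smooth, and it extends holomorphically to $S\times B$. For $s$ near $0$ and $\lambda$ near $\lambda_0$ it has $k$ zeros on $\{s\}\times(\lambda\cap B)$, counted with multiplicity. The local monodromy at any point of this disc is $T_v^{\operatorname{ord}q}$. Outside the $20$ balls the fibres over $\lambda$ remain smooth.
\end{proof}

We can now recover a general threefold from its theta constants.

\begin{prop}\label{prop:three}
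There is a dense Zariski open set $\cA^\circ\subset\cA$ whose points $A$ have the following properties. The only polarised automorphisms of $A$ are $\pm1$, the points $[Z],r_1,r_2,r_3$ are distinct and lie in $I^\circ$, and
\[
 A\cong P([Z],r_i)\qquad\text{for }i=1,2,3,
\]
compatibly with the level structures. Conversely, for general $(p,r)\in I\times I$ the threefold $P(p,r)$ lies in $\cA^\circ$ and has $[Z]=p$ and $r\in\{r_1,r_2,r_3\}$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:SJ} and \ref{lem:forms}(ii), the maps
\[
 I\times I\overset{P}{\dashrightarrow}\cA\overset{[W]}{\dashrightarrow}\mathrm{Gr}(2,5)
\]
between sixfolds are dominant, and there is a fixed $g_1\in\fS_6$ with $g_1r\in\{r_1,r_2,r_3\}$. So for very general $r$, the general fibres of $f^r$ give the general lines through $g_1r$. Such a line is determined by its point $[Z]$, hence $[Z]$ is dominant on $\IP^3$. It is also $G$-invariant. Proposition~\ref{prop:degree} gives $[Z]=g_2p$, where $g_2\in\fS_6$ can be taken independent of $r$ because $I\times I$ is irreducible.

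The map $P$ is equivariant for the change of level structure, which acts diagonally on $I\times I$. So $g_2$ is central, and $g'r\in\{r_1,r_2,r_3\}$ for every conjugate $g'$ of $g_1$. Every non-trivial conjugacy class of $\fS_6$ has more than three elements, hence $g_1=g_2=1$.

Let $\Omega$ be general. By Lemma~\ref{lem:SJ} we have $A_\Omega\cong P(p,r)$ with $r_2\in\fS_6\cdot r$, and we may adjust $(p,r)$ so that the level structures agree. The three points $r_i$ lie in different $\fS_6$-orbits, since the line is general. Thus $r=r_2$ and $p=[Z]$. The same holds for $r_1$ and $r_3$, because $\Gamma_0$ permutes the $r_i$ transitively. The remaining conditions hold on a dense open set.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $r\in I^\circ$. The curve $C(Q(z),r)$ is singular if and only if $\delta_r(z)=0$. The Kummer quartic in \ref{I4} is $Q^{-1}(\IT_rI)$.
\end{lemma}

\begin{proof}
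Let $r$ be very general. By Proposition~\ref{prop:three}, the residual points of the line through $r$ and $Q(z)$ are the points $r_i$ of the fibre of $f^r$. By \eqref{eq:expansion}, two of them are at distance $O(|q|^{1/2})$ near a general singular fibre, so $\delta_r=O(q)$ there. Hence $\Delta_r$ contains the $16$ planes and twice the Kummer quartic. Both divisors have degree $24$, so they are equal, and \eqref{eq:delta} identifies the quartic. These equalities extend to all $r\in I^\circ$ by continuity.
\end{proof}

\subsection{Arbitrary fibrations}

\begin{definition}
We call $f$ \emph{standard} if the family of bases over its Kuranishi space $S$ can be identified with $S\times\IP^3$ so that the following hold. Here $V\subset S\times\IP^3$ denotes the locus of smooth fibres.
\begin{enumerate}[label=(\alph*)]
\item Every element of $G$ is induced by an automorphism of the family over $S$ that is trivial on $H^2$.
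\item There is a level structure over $V$ for which the general point $(s,z)$ maps to $\cA^\circ$ and has $[Z]=Q(z)$.
\item There is a holomorphic map $y\colon S\to\IP^4\setminus\Sing I$ such that the line $[W]$ at $(s,z)$ passes through $y(s)$.
\end{enumerate}
\end{definition}

Suppose that $f$ is standard, and put $y=y(0)$. By Proposition~\ref{prop:three}, Lemma~\ref{lem:smooth} and continuity, the general fibre of $f$ is then $P(Q(z),r)$ for each residual point $r$ of the line through $y$ and $Q(z)$.

\begin{theorem}\label{thm:standard}
Every Lagrangian fibration of type OG6 is standard, and $W\neq0$ on its general fibre.
\end{theorem}

\begin{proof}
We start with $f^r$. The translations in \ref{L5} extend over $S$ by \ref{L2}. Projective representations of a finite group are rigid, so we can trivialise the bases as in (a). By Lemma~\ref{lem:star} the natural level structure extends over $V$. The translations preserve it at $s=0$, and hence for all $s$. For small $s$ the map $[Z]$ is still dominant. Proposition~\ref{prop:degree} now gives $[Z]=g_s\circ Q$ and a point $y(s)$. By continuity $g_s=g_0=1$. The point $y(s)$ is the intersection of two of the lines, so it is holomorphic in $s$, and $y(0)=r$. Thus $f^r$ is standard.

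Being standard is an open condition. By \ref{L2} it suffices to prove the theorem for a fibration whose Kuranishi space $S$ contains a standard point. Let $S'\subset S$ be a small ball about that point.

The automorphisms in (a) extend from $S'$ to $S$. Since $G$ is its own centraliser in $\mathrm{PGL}_4$, the equivariant identifications of the bases with $\IP^3$ form a finite covering of $S$. So the given identification extends. The group $\pi_1(V)$ is generated by meridians of the divisors in the complement of $V$. Each such divisor maps onto $S$, so its meridian can be taken over $S'$. Hence the level structure extends to $V$. By analytic continuation, (b) holds over $S$, and for general $s\in S$ the lines $[W]$ pass through a common point $y(s)$.

Choose general points $s_n\to0$ such that $y(s_n)$ converges to some $y_0\in\IP^4$, and let $z$ be very general. The fibres $A_n$ over $(s_n,z)$ lie in $\cA^\circ$ and converge in $\cA$ to the fibre $A$ over $(0,z)$.

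We claim that $y_0\notin\Sing I$. Otherwise, by \ref{I1}, the line through $y_0$ and $Q(z)$ has residual divisor $2y_0+r$, with $r\in I^\circ$ different from $Q(z)$. Then $\delta_r(z)=0$ and $Q(z)\notin\IT_rI$. By Lemma~\ref{lem:smooth} and \ref{I4}, the curve $C(Q(z),r)$ is nodal and not of compact type. Choose residual points $r^{(n)}\to r$ on the lines through $y(s_n)$ and $Q(z)$. The Jacobians of the curves $C(Q(z),r^{(n)})$ then leave every compact subset of their moduli space. But they are related to $A_n\times J_{r^{(n)}}$ by polarised isogenies of fixed degree, and both factors converge. This proves the claim.

So the line through $y_0$ and $Q(z)$ is transversal to $I$ and has a residual point $r\in I^\circ$. The curve $C(Q(z),r)$ is smooth by Lemma~\ref{lem:smooth}, and passing to the limit gives $A\cong P(Q(z),r)$. By Lemma~\ref{lem:SJ}, one of the $R_i$ is non-zero at $A$. The points $r_1,r_2,r_3$ of $A_n$ have three distinct limits, and $R_1+R_2+R_3=0$. It follows that all $R_i$ are non-zero at $A$ and that $W\neq0$ there.

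Thus $[W]$ is holomorphic near $(0,z)$. Intersecting the lines for two general choices of $z$ shows that $y$ extends holomorphically near $0$, with $y(0)=y_0$. This is (c).
\end{proof}

We call $y$ the \emph{parameter} of $f$. It is the common point of the lines $[W]$ of the general fibres. So up to the choice of level structure, that is, up to $\fS_6$, it depends only on the equivalence class of $f$.

\subsection{General singular fibres}

\begin{prop}\label{prop:sing}
Let $f$ have parameter $y$, and let $D\subset\IP^3$ be a prime divisor of multiplicity $k\geq0$ in $\Delta_y$. The local monodromy of $f$ about $D$ is the $k$-th power of a simple transvection, and the general fibre over $D$ has type $\mathrm I_k$.
\end{prop}

\begin{proof}
Let $\cF$ be the $\IP^3$-bundle over $\IP^3$ of pairs $(z,\ell)$, where $\ell$ is a line through $Q(z)$. Let $\cD\subset\cF$ be the divisor defined by the discriminant of the residual cubic. Let $\cF^\circ\subset\cF\setminus\cD$ be the open set where some residual point $r\neq Q(z)$ lies in $I^\circ$. On its complement in $\cF\setminus\cD$, the line joins two points of the surface $I\setminus I^\circ$. So this complement has codimension at least two.

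By Lemma~\ref{lem:smooth} and Proposition~\ref{prop:three}, the rule $(z,\ell)\mapsto P(Q(z),r)$ defines a dominant map $\cF^\circ\to\cA$ that lifts locally to $\IH_3$. Continuation of the lifts gives a homomorphism
\[
 \rho\colon\pi_1(\cF\setminus\cD)=\pi_1(\cF^\circ)\longrightarrow\Gamma_0/\pm1 .
\]
Let $\iota_y(z)\in\cF$ be given by the line through $y$ and $Q(z)$, so that $\iota_y^*\cD=\Delta_y$. The monodromy of $f$ agrees with $\rho\circ\iota_{y*}$ up to sign. To see this, deform a loop inside $V\subset S\times\IP^3$ into the preimage of $\cA^\circ$, where the moduli map determines the monodromy up to sign.

Let $\cD^\circ\subset\cD$ be the open set where $\ell$ is ordinary. The divisor $\cD$ is smooth along $\cD^\circ$, because turning $\ell$ about $Q(z)$ moves the double residual point transversally off $I$. On $\cD^\circ$ let $r$ denote the simple residual point. By \ref{I3} the locus $r=Q(z)$, where $\ell$ is bitangent, has dimension at most four. Outside it, $(z,r)$ determines $\ell$, and $z$ lies on $\Delta_r$ but not on $Q^{-1}(\IT_rI)$.

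Every component of $\cD^\circ$ has dimension five. It therefore contains a point $\iota_r(z)$ with $r$ very general and $z$ general on one of the $16$ planes. There $\iota_r$ is transversal to $\cD$. By Lemma~\ref{lem:star}, the homomorphism $\rho$ sends every meridian of $\cD^\circ$ to the class of a simple transvection.

By Lemma~\ref{lem:lines}(i), a general point of $D$ is mapped by $\iota_y$ to $\cD^\circ$ or to $\cF\setminus\cD$. So the local monodromy about $D$ is $\pm T_v^k$ with $T_v$ simple. By \ref{L4} the sign is positive and the fibre has type $\mathrm I_k$.
\end{proof}

\section{Description of the moduli space}\label{sect:moduli}

\subsection{Rational sections}

\begin{prop}\label{prop:section}
Every Lagrangian fibration of type OG6 has a projective twist with a rational section.
\end{prop}

\begin{proof}
By \ref{L3} we may assume that $X$ is projective and that $h$ is the class of a line bundle $H$. Over $B=\IP^3\setminus\Delta_y$ the fibration is a torsor under an abelian scheme $A$. By Theorem~\ref{thm:standard}, the kernel of the polarisation $A\to A^\vee$ is the constant group $G$. Pulling back $H$ along $a\mapsto a+x$, for $x\in X_B$, defines a $G$-torsor
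\[
 X_B\longrightarrow\Pic^h(A/B).
\]
The target has a canonical section, given on each fibre by the unique symmetric bundle $L_{11}$ all of whose sections are odd. Its preimage is a $G$-torsor $Y\to B$.

Let $K$ be the fraction field of the strict henselisation of $\IP^3$ at the generic point of a component of $\Delta_y$, with monodromy $T_v^k$. The fibre there is reduced, so $X(K)\neq\emptyset$. The isogeny $A\to A^\vee$ is \'etale and surjective on the identity components of the N\'eron models. The component groups are the torsion subgroups of the coinvariants of $T_v^k$ on $\Lambda$ and on $\Lambda^\vee$. Since $\langle v,\Lambda\rangle=\IZ$, both equal $\IZ v/k\IZ v$. Hence $A(K)\to A^\vee(K)$ is onto, and $Y(K)\neq\emptyset$.

So $Y$ is unramified in codimension one. By purity it extends to an \'etale cover of $\IP^3$, which is trivial. Each of its components is a rational section.
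\end{proof}

In particular, the abelian scheme $A$ determines the equivalence class of $f$.

\subsection{Every parameter occurs}

The monodromy group of type OG6 is $\mathrm O^+(H^2(X,\IZ))$ \cite{MR}. Together with the Torelli theorem \cite{Mar1}, the surjectivity of the period map for Lagrangian fibrations \cite{SV2} and \ref{L3}, this shows that equivalence classes of fibrations correspond to Hodge structures on $L^\perp/L$. They are thus the points of the four-dimensional quotient $\cM$ of the period domain by $\mathrm O^+(U^2\oplus\langle-2\rangle^2)$.

Let $\overline\cM$ be the Baily--Borel compactification. Its boundary is an irreducible curve. Indeed, the discriminant form has no non-zero isotropic element, so every primitive isotropic plane lies in a direct summand $U^2$. The complement is even and negative definite of determinant four, hence equal to $\langle-2\rangle^2$. So there is one orbit of isotropic planes, and every isotropic line lies in such a plane.

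\begin{theorem}\label{thm:moduli}
The parameter defines an isomorphism $\bar y\colon\cM\to(\IP^4\setminus\Sing I)/\fS_6$.
\end{theorem}

\begin{proof}
The map $\bar y$ is holomorphic by Theorem~\ref{thm:standard}. It is algebraic, because meromorphic functions extend across the boundary of $\overline\cM$, which has codimension three.

The point $y$ determines the moduli map $\IP^3\setminus\Delta_y\to\cA$. A polarised abelian scheme with this moduli map is determined by its monodromy representation and a local lift of the map to $\IH_3$. There are only countably many choices. By Proposition~\ref{prop:section} the fibres of $\bar y$ are countable, so $\bar y$ is quasi-finite and dominant.

For general $y$, the general fibre has only the automorphisms $\pm1$. The abelian schemes of two fibrations with parameter $y$ then differ by a quadratic character of $\pi_1(\IP^3\setminus\Delta_y)$. Both have unipotent local monodromies, so the character is trivial on all meridians, and hence trivial. Thus $\bar y$ is birational. By Zariski's main theorem it is an open embedding into $\IP^4/\fS_6$.

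The variety $\cM$ contains complete curves, and every non-zero effective divisor on $\IP^4/\fS_6$ is $\mathbb Q$-Cartier and ample. So the complement of the image has codimension at least two. The birational map $\overline\cM\dashrightarrow\IP^4/\fS_6$ between normal projective varieties is therefore an isomorphism in codimension one. It takes an ample divisor to an ample divisor, so it is an isomorphism. The boundary of $\overline\cM$ is an irreducible curve containing $\Sing I/\fS_6$, hence equal to it.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and \ref{thm:B}]
Let $y\notin\Sing I$. By Theorem~\ref{thm:moduli}, there is exactly one equivalence class of fibrations with parameter in $\fS_6\cdot y$. We change the level structure and the coordinates on the base so that the parameter is $y$. Let $f_y$ be a representative as in Proposition~\ref{prop:section}. It has the required fibres by Theorem~\ref{thm:standard}, which proves Theorem~\ref{thm:A}. Theorem~\ref{thm:B} follows from Proposition~\ref{prop:sing}, Lemma~\ref{lem:lines}(ii) and \ref{L4}.
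\end{proof}

\section{Further remarks}\label{sect:remarks}

\subsection{General singular curves on K3 surfaces}

In \cite[\S5.1]{CKLR} the following statement is proved for sufficiently positive linear systems, and it is suggested that it always holds. It is a consequence of biduality and the results of Saint-Donat \cite{SD}. We use the notion of an extended ADE curve from \cite{CKLR}.

\begin{prop}
Let $M$ be a line bundle on a K3 surface with $M^2>0$, such that the general member of $|M|$ is smooth and connected. The general member of each divisorial component of the discriminant of $|M|$ is an integral curve with one node or an extended ADE curve.
\end{prop}

\begin{proof}
By \cite{SD}, all members of $|M|$ are $2$-connected. The morphism defined by $|M|$ contracts the $(-2)$-curves orthogonal to $M$. It then maps the resulting surface to a normal surface $Y$, either isomorphically or as a double cover of a surface of minimal degree. Let $B$ be the branch curve, empty in the first case.

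Each divisorial component of the discriminant is the dual variety of $Y$, of a component of $B$, or of a singular point of $Y$ or $B$. By biduality these duals are distinct, and in the first two cases the general hyperplane has a single non-degenerate point of contact.

In the first two cases we therefore get a curve with one node, unless the hyperplane is tangent to $Y$ and the map has degree two. A $2$-connected curve with one node is integral. In the exceptional case the hyperplane section is nodal of arithmetic genus zero, hence reducible. Its preimage is reducible and $2$-connected with two nodes, so it has type $\tilde A_1$.

Next take the hyperplanes through a singular point of $Y$ or $B$ that is not the vertex of a cone $Y$. Their equations generate a reduction of the maximal ideal of the rational double point above it. So the fixed part of this system is the fundamental cycle $C_0$, and $|M-C_0|$ has no base points. Its general member is smooth and transversal to the support of $C_0$. It is connected: either $(M-C_0)^2=M^2-2>0$, or it has genus one components and degree two with respect to $M$, which has degree at least two on every elliptic curve. Its intersection number with a component $N$ of $C_0$ is $-C_0\cdot N$, so it supplies the extending vertex of the Dynkin graph.

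Finally, if $Y$ is a cone, then by \cite[Prop.~5.7]{SD} the class $M$ is one of
\[
 4E+2N_0,\quad 3E+2N_0+N_1,\quad 2E+N_0+N_1,\quad 2E+2N_0+\dots+2N_k+N_{k+1}+N_{k+2}.
\]
Here $|E|$ is the elliptic pencil given by the rulings, and the $N_i$ are the $(-2)$-curves over the vertex. A general hyperplane through the vertex contains distinct general rulings. We obtain curves of types $\tilde D_4$, $\tilde D_4$, $\tilde A_3$ and $\tilde D_{k+4}$.
\end{proof}

\subsection{Relation to work of Verra, Matsumoto and Sawon}

The description of the Prym map in genus three by $|2\Theta|/J[2]$ is due to Verra \cite{Ver}. It was applied to O'Grady's sixfold in \cite{Rap,MRS,MW}. Proposition~\ref{prop:three} adds that the three double covers which give the same $(1,2,2)$-polarised threefold have collinear Prym varieties on $I$, and that the fourth point of the line recovers the curves.

The abstract isomorphism $\overline\cM\cong\IP^4/\fS_6$ is known from Matsumoto's work on K3 surfaces branched along six lines \cite{Mts}. The new content of Theorem~\ref{thm:moduli} is that a point of $\IP^4$ can be read off from the fibres, and that it determines them explicitly. Degree computations on a line in the base were used by Sawon to study fibrations by Jacobians \cite{Saw1}.

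The $X_y$ form a family of codimension one in a moduli space of polarised manifolds, as do the varieties of \cite{LSV}. Our description covers the general smooth fibres and the fibres over the general points of the discriminant. The existence of a smooth total space comes from deformation theory and the period map, and we do not describe the singular fibres in codimension two and three.

\end{document}
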